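\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Va}{\mathcal{V}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Holomorphic semigroups, Radon partitions, and wild groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 46B85, 52A35}
\keywords{Gromov's random groups, fixed points, uniform convexity}

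\begin{abstract}
Naor and Silberman proved that Gromov's expander-based random group has the
fixed point property on a uniformly convex metric space, provided that the
expanders satisfy a nonlinear Poincar\'e inequality with values in that space.
We remove this hypothesis for all uniformly convex Banach spaces and for all
finite-dimensional uniformly convex metric spaces. For the first class the
hypothesis is a long-standing open problem, and for the second it can be false.
For arbitrary uniformly convex metric spaces we allow the Poincar\'e constant to
grow logarithmically in the size of the graph.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We prove fixed point theorems for the random groups that Gromov~\cite{Gro}
associated with expander graphs. Gromov and Silberman~\cite{Sil} showed that
these groups have property $(T)$. Naor and Silberman~\cite{NS} then identified
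two conditions on a metric space that force every isometric action of such a
group to have a fixed point: uniform convexity, and a Poincar\'e inequality for
maps from the expanders to the space. Our purpose is to show that the first
condition suffices by itself whenever the space is linear or
finite-dimensional.

Let $p\in[2,\infty)$ and $c\in(0,1]$. A complete geodesic metric space $(Y,d_Y)$
is \emph{$p$-uniformly convex with constant $c$} if for all $x,y,z\in Y$, every
geodesic $t\mapsto[y,z]_t$ from $y$ to $z$, and all $t\in[0,1]$,
\begin{equation}\label{eq:conv}
d_Y(x,[y,z]_t)^p\le(1-t)d_Y(x,y)^p+td_Y(x,z)^p-ct(1-t)d_Y(y,z)^p .
\end{equation}
It is \emph{uniformly convex} if this holds for some $p$ and $c$. Complete $\CAT$
spaces are the case $p=2$, $c=1$. We write $\dim Y$ for the supremum of the
topological dimensions of the compact subsets of $Y$. Banach spaces are real.

For $k\ge3$ and $\sigma\in(0,1)$, a \emph{$(k,\sigma)$-expander} is a finite
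connected simple $k$-regular graph $G=(V,E)$ whose transition matrix has second
largest eigenvalue at most $1-\sigma$. We always put $N=|V|$. A sequence of graphs
has \emph{high girth} if their girths are at least $\eta\log N$ for some fixed
$\eta>0$. The Poincar\'e inequality of~\cite{NS} requires that every
$f\colon V\to Y$ satisfy
\begin{equation}\label{eq:poin}
\frac1{N^2}\sum_{u,v\in V}d_Y(f(u),f(v))^p\le
\frac{\gamma}{|E|}\sum_{uv\in E}d_Y(f(u),f(v))^p .
\end{equation}

To obtain the random group $\G(G,d,j)$, label the edges of $G$ by independent
uniformly random words of length $j$ in $d$ generators and their inverses, and
impose as relations all words read along cycles (see Section~\ref{sec:model}).
The main theorem of~\cite{NS} says that if a high girth sequence $\{G_n\}$
satisfies~\eqref{eq:poin} with a fixed $\gamma$, then with probability tending to
$1$ every isometric action of $\G(G_n,d,j)$ on the $p$-uniformly convex space $Y$
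has a fixed point. We prove the following.

\begin{thm}\label{thm:main}
Let $\{G_n\}$ be $(k,\sigma)$-expanders on $N_n\to\infty$ vertices. Fix $d\ge2$,
$j\ge1$, $p\ge 2$, $c\in(0,1]$ and $D\in\mathbb N$. There is
$\kappa=\kappa(k,\sigma,d,j,p,c)>0$ such that, with probability tending to $1$, the
group $\G(G_n,d,j)$ has a fixed point in each of its isometric actions on
\begin{enumerate}
\item[(a)] every Banach space that is $p$-uniformly convex with constant $c$;
\item[(b)] every uniformly convex metric space of dimension at most $D$, provided
that $\{G_n\}$ has high girth;
\item[(c)] every metric space that is $p$-uniformly convex with constant $c$ and for
which $G_n$ satisfies~\eqref{eq:poin} with $\gamma\le\kappa\log N_n$.
\end{enumerate}
\end{thm}

For high girth sequences and large $j$, these groups are torsion-free and
non-elementary hyperbolic with probability tending to $1$; see
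\cite{Gro,Oll,AD}. In particular, for every $D$ there is an infinite torsion-free
hyperbolic group with the fixed point property on all complete $\CAT$ spaces of
dimension at most $D$. Taking all the graphs at once removes the dependence on
$p$, $c$ and $D$.

\begin{thm}\label{thm:monster}
Let $G$ be the disjoint union of $(k,\sigma)$-expanders $G_n$ with $N_n\to\infty$,
and let $d\ge2$, $j\ge1$. Almost surely, every uniformly Lipschitz affine action of
$\G(G,d,j)$ on a superreflexive Banach space has a fixed point. If $\{G_n\}$ has
high girth, then almost surely so does every isometric action on a
finite-dimensional uniformly convex metric space.
\end{thm}

For large $j$ and a sufficiently sparse high girth sequence, $\G(G,d,j)$ is
infinite with positive probability~\cite{Gro,Oll,AD}. One cannot replace
``superreflexive'' by ``reflexive'' in Theorem~\ref{thm:monster}, since every
countable group acts properly on a reflexive space~\cite{BG}. Nor can
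Theorem~\ref{thm:main}(a) hold for all $p$ simultaneously, since every hyperbolic
group acts properly on some $\ell_p$~\cite{Yu}.

Deducing part (a) from~\cite{NS} would require high girth graphs that
satisfy~\eqref{eq:poin} in every uniformly convex Banach space. The existence of
such super-expanders of logarithmic girth is open \cite[Sec.~1.1]{MN},
\cite{Alt}. We bypass this question with an inequality that is weaker
than~\eqref{eq:poin} but holds for all expanders (Corollary~\ref{cor:meso}). To our
knowledge, the earlier Banach space fixed point theorems for random groups assume
more than uniform convexity. The most general ones, due to de Laat and de la
Salle~\cite{LS1} and Oppenheim~\cite{Op1,Op2} in the triangular and density models,
concern the uniformly curved spaces of Pisier~\cite{Pi3}. That class contains the
known examples of superreflexive spaces, but it is not known to contain all of them
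(see~\cite{Op2}). Certain higher rank lattices were already known to have fixed
points on all superreflexive spaces~\cite{Laf,LS2}.

In the setting of part (b), the hypothesis of~\cite{NS} can fail. By
Kondo~\cite{Kon}, high girth expanders embed with bounded distortion in
two-dimensional $\CAT$ cones, for which the best $\gamma$ in~\eqref{eq:poin} has order
$(\log N)^p$. The theorems for $\CAT$ targets in \cite{IKN,FT,Toy} all pass through a
Poincar\'e inequality. Fixed points on finite-dimensional $\CAT$ spaces have been
obtained for other groups by using torsion~\cite{ABJ} or the vanishing of the drift
of a random walk~\cite{Ize,HIJKW}. The latter method, together with the argument of
Gruber, Sisto and Tessera~\cite{GST}, suggests another route to the $\CAT$ case of
Theorem~\ref{thm:monster}, but that argument needs infinitely many graphs. A
hyperbolic group with no proper cocompact action on a proper $\CAT$ space was recently
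constructed in~\cite{OAI}. Part (b) bounds the dimension but assumes nothing about
the action.

Part (c) contains the main theorem of~\cite{NS}. It also improves the range
$\gamma=o(\sqrt{\log N/\log\log N})$ obtained there, and it drops the girth
assumption. For $\CAT$ spaces and high girth graphs, the range $\gamma\le\kappa\log N$
can be extracted from the work of Izeki, Kondo and Nayatani~\cite{IKN}.

We have not been able to decide whether~\eqref{eq:poin} can be dropped for all
uniformly convex metric spaces. What remains is the nonlinear, infinite-dimensional
case. A positive answer would give an infinite finitely generated group with the
fixed point property on all complete $\CAT$ spaces, and to our knowledge no such
group is known (see~\cite{Pan}).

\medskip
\noindent{\bf Overview of the paper.} Section~\ref{sec:background} collects facts
about uniform convexity. Section~\ref{sec:averaging} shows that a fixed point exists
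once the displacement of the random walk grows too slowly between two time scales.
The random walk on $G$ simulates the walk on the group only for a small multiple of
$\log N$ steps. In Section~\ref{sec:banach} we use holomorphic semigroups to show that
maps into a uniformly convex Banach space attain their full spread much earlier than
that. Section~\ref{sec:radon} develops a substitute in finite dimension, based on
Radon partitions. Section~\ref{sec:model} describes the random group, and
Section~\ref{sec:fixed} proves the theorems.

\medskip
\noindent{\bf Notation.} $B(z,R)$ is a closed ball, and $\|\cdot\|_1$ is the $\ell_1$
norm of a signed measure on a finite set. Terms $o(1)$ refer to $N\to\infty$ and never
depend on the space or on the action.

\section{Background on uniformly convex spaces}\label{sec:background}

Let $Y$ satisfy~\eqref{eq:conv}. Open and closed balls in $Y$ are convex, and
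\begin{equation}\label{eq:mid}
x,x'\in B(z,R),\quad d_Y(x,x')\ge\vartheta R\quad\Longrightarrow\quad
[x,x']_{1/2}\in B\big(z,(1-c\vartheta^p/4)^{1/p}R\big).
\end{equation}
By~\eqref{eq:mid} and completeness, a nonempty closed convex set has a unique point
nearest to any given point.

The point $w=[y,z]_t$ is uniquely determined by $(y,z,t)$ and depends continuously on
this triple. Indeed, let $\ell=d_Y(y,z)$, and suppose that $d_Y(y,x_i)\to t\ell$ and
$d_Y(z,x_i)\to(1-t)\ell$, while $d_Y(x_i,w)$ is bounded below by a positive number.
By~\eqref{eq:conv}, for large $i$ a midpoint of $x_i$ and $w$ is at distance less than
$t\ell$ from $y$ and less than $(1-t)\ell$ from $z$, which is impossible.

Let $Z$ be a random point of $Y$ taking finitely many values, and put
$\Var(Z)=\inf_{x}\E\,d_Y(x,Z)^p$. The infimum is attained at a unique point $c_p(Z)$, and
\begin{equation}\label{eq:var}
\E\,d_Y(x,Z)^p\ge\Var(Z)+c\,d_Y(x,c_p(Z))^p\qquad(x\in Y);
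\end{equation}
see \cite[Sec.~3.1]{NS}.

\section{Averaging on metric spaces}\label{sec:averaging}

Let $S=\{s_1^{\pm1},\dots,s_d^{\pm1}\}$, and let a group generated by $S$ act
isometrically on a space $Y$ satisfying~\eqref{eq:conv}. Let $X_n$ be a uniformly random
word in $S^n$. For $y\in Y$ set
\[
\En_n(y)=\E\,d_Y(y,X_ny)^p,\qquad \Va_n(y)=\Var(X_ny),\qquad
\Theta_n(y)=\max_{i\le n}\En_i(y)^{1/p}.
\]
Clearly $\Va_n\le\En_n$. Conditioning on the first letter of $X_{n+1}$ shows that
$\Va_n\le\Va_{n+1}$. Since $X_{2i}$ has the law of $X_i^{-1}X_i'$, where $X_i'$ is an
independent copy of $X_i$, we have $\En_{2i}^{1/p}\le2\Va_i^{1/p}$. Also
$\En_{2i+1}^{1/p}\le\En_{2i}^{1/p}+\En_1^{1/p}$. Hence
\begin{equation}\label{eq:theta}
\Theta_n(y)\le2\Va_n(y)^{1/p}+\Theta_1(y).
\end{equation}

The next lemma replaces the averaging estimate of \cite[Sec.~3.3]{NS}. Its proof is a
telescoping argument of the kind used for martingales in \cite{Pi1,MN}.

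\begin{lem}\label{lem:avg}
For all integers $n,t\ge1$ and every $y\in Y$ there is $z\in Y$ with
\[
d_Y(y,z)\le2\Theta_{nt}(y)\qquad\text{and}\qquad
\Theta_t(z)\le4\Big(\frac3{cn}\Big)^{1/p}\Theta_{nt}(y).
\]
\end{lem}

\begin{proof}
Let $g$ be a random word whose law is the average of the laws of $X_0$, $X_1$ and $X_t$,
and let $g_1,g_2,\dots$ be independent copies of $g$. Put $Z_i=g_i\cdots g_1y$ and
$z_i=c_p(Z_i)$. For $i\le n$ we have
$\Var(Z_i)\le\E\,d_Y(y,Z_i)^p\le\Theta_{nt}(y)^p$, and so
$d_Y(y,z_i)\le2\Theta_{nt}(y)$. By~\eqref{eq:var},
\[
\Var(Z_{i+1})=\E\,d_Y(g_{i+1}^{-1}z_{i+1},Z_i)^p\ge
\Var(Z_i)+c\,\E\,d_Y(z_{i+1},gz_i)^p .
\]
Summing over $0\le i<n$, we find an $i$ with
$\E\,d_Y(z_{i+1},gz_i)^p\le\Theta_{nt}(y)^p/(cn)$. Put $z=z_i$ and
$h^p=3\Theta_{nt}(y)^p/(cn)$. Each of
\[
d_Y(z_{i+1},z)^p,\qquad \E\,d_Y(z_{i+1},X_1z)^p,\qquad \E\,d_Y(z_{i+1},X_tz)^p
\]
is then at most $h^p$. Thus $\Theta_1(z)\le2h$ and $\Va_t(z)\le h^p$, and
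\eqref{eq:theta} gives $\Theta_t(z)\le4h$.
\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that $\Theta_{nt}(y)\le K\Theta_t(y)$ for all $y\in Y$, where $K\ge 1$ and
$n\ge3(8K)^p/c$. Then the action has a fixed point.
\end{prop}

\begin{proof}
Iterating Lemma~\ref{lem:avg} gives points $y_i$ with
$\Theta_t(y_{i+1})\le\frac12\Theta_t(y_i)$ and $d_Y(y_i,y_{i+1})\le2K\Theta_t(y_i)$. They
converge to a point at which $\Theta_1$ vanishes.
\end{proof}

\section{Poincar\'e inequalities in Banach spaces}\label{sec:banach}

Let $G$ be a $(k,\sigma)$-expander with transition matrix $P$, and put $\Delta=I-P$. Let
$(W_i)_{i\ge0}$ be the simple random walk on $G$, started at a uniformly random vertex.

\begin{defn}
We say that $G$ satisfies a \emph{Poincar\'e inequality at scale $t$} in $Y$, with
constant $\gamma\ge1$, if every $f\colon V\to Y$ satisfies
\begin{equation}\label{eq:meso}
\frac1{N^2}\sum_{u,v\in V}d_Y(f(u),f(v))^p\le
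\gamma\max_{1\le i\le t}\E\,d_Y(f(W_0),f(W_i))^p .
\end{equation}
\end{defn}

Scale $1$ is~\eqref{eq:poin}. At a sufficiently large multiple of $\log N$ the
inequality holds in every metric space, with $\gamma$ depending only on $p$. We shall
reach a scale $o(\log N)$.

The first two steps of the next proof reproduce Pisier's theorem~\cite{Pi2} that
symmetric Markov semigroups are holomorphic on functions with values in a uniformly
convex space, which rests on a criterion of Kato~\cite{Kat}. Mendel and Naor~\cite{MN}
used holomorphy to obtain decay of the heat semigroup on the tail space of the discrete
cube. Here we combine it with a trivial bound that loses a factor of $N$.

\begin{thm}\label{thm:resolvent}
There are $\theta\in(0,1)$ and $C>0$, depending only on $p$ and $c$, with the following
property. If $X$ is a Banach space that is $p$-uniformly convex with constant $c$, then
every $f\colon V\to X$ of mean zero satisfies
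\[
\|f\|\le\frac{C(\log N)^\theta}{\sigma}\|\Delta f\|,
\qquad\text{where }\|f\|^p=\frac1N\sum_{v\in V}\|f(v)\|_X^p .
\]
\end{thm}

\begin{proof}
Let $\mathcal B$ be the space of mean zero functions with this norm. Complexify it by
setting $\|f+ig\|=\max_\varphi\|f\cos\varphi-g\sin\varphi\|$. This does not change the
norms of real operators. On $\mathcal B$ the spectrum of $\Delta$ lies in $[\sigma,2]$.
Write $\Rs(z)=(\Delta-z)^{-1}$ and $T_t=e^{-t\Delta}$. We must bound $\|\Rs(0)\|$.

\emph{Step 1.} We claim that $\|I-T_t\|\le2-\delta$ for all $t>0$, where $\delta=c/(4p)$.
Let $U_0,U_1,U_2$ be a stationary Markov chain with the symmetric stochastic matrix
$T_{t/2}$. Given $U_1$, the vertices $U_0$ and $U_2$ are independent and identically
distributed. If $f$ is real and $\|f\|=1$, then Jensen's inequality and~\eqref{eq:conv}
give
\[
\|T_{t/2}f\|^p\le\E\Big\|\frac{f(U_0)+f(U_2)}2\Big\|_X^p
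\le1-\frac c4\,\E\|f(U_0)-f(U_2)\|_X^p\le1-\frac c4\|f-T_tf\|^p .
\]
So either $\|f-T_tf\|\le1$, or $\|T_tf\|\le\|T_{t/2}f\|\le(1-c/4)^{1/p}\le1-\delta$. The
claim follows.

\emph{Step 2.} By Step 1, the operator $I+T_t=2I-(I-T_t)$ has an inverse of norm at most
$1/\delta$. For real $\xi\ne0$ and $t=\pi/|\xi|$,
\[
(\Delta-i\xi)\int_0^te^{i\xi s}T_s\,ds=I+T_t .
\]
Hence $\|\Rs(i\xi)\|\le H/|\xi|$, where $H=\pi/\delta$. Let $z=x+i\xi\neq0$. If
$|x|\le|\xi|/(2H)$, a Neumann series gives $\|\Rs(z)\|\le2H/|\xi|$, while $|z|\le2|\xi|$.
If $x<-|\xi|/(2H)$, then $\Rs(z)=\int_0^\infty e^{sz}T_s\,ds$ has norm at most $1/|x|$,
while $|z|\le(1+2H)|x|$. Therefore, with $\psi=\arctan(2H)<\pi/2$,
\begin{equation}\label{eq:sector}
\|z\Rs(z)\|\le4H\qquad\text{whenever }|\arg z|\ge\psi .
\end{equation}

\emph{Step 3.} For $|z|\le\sigma/2$, the operator $\Rs(z)$ is given by a complex $N\times N$
matrix of $\ell_2$ operator norm at most $2/\sigma$. The entries of its real and imaginary
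parts are at most $2/\sigma$ in absolute value. So $\|\Rs(z)\|\le4N/\sigma$ on $\mathcal B$,
and $\|z\Rs(z)\|\le2N$.

Fix $\theta\in(2\psi/\pi,1)$ and put $\Lambda=(\log N)/\cos(\psi/\theta)\ge1$. The function
\[
\Phi(z)=z\Rs(z)\exp\big(-\Lambda(2z/\sigma)^{1/\theta}\big)
\]
is continuous on the sector $\{|\arg z|\le\psi,\ |z|\le\sigma/2\}$ and holomorphic inside it.
The exponential factor has modulus at most $1$ throughout the sector, and at most $1/N$ on
its arc. Thus $\|\Phi\|\le4H$ on the boundary, and hence on the whole sector. Together
with~\eqref{eq:sector}, this gives $\|z\Rs(z)\|\le4eH$ on the entire circle
$|z|=\frac\sigma2\Lambda^{-\theta}$. Since $\Rs$ is holomorphic in the disc bounded by this
circle, $\|\Rs(0)\|\le8eH\Lambda^\theta/\sigma$.
\end{proof}

\begin{cor}\label{cor:meso}
With $X$, $C$ and $\theta$ as above, $G$ satisfies~\eqref{eq:meso} in $X$ with $\gamma=4^p$ and
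$t=\lceil C\sigma^{-1}(\log N)^\theta\rceil$.
\end{cor}

\begin{proof}
We may assume that $f$ has mean zero. Put $g=\frac1t\sum_{i=0}^{t-1}P^if$. By
Theorem~\ref{thm:resolvent}, $\|g\|\le t\|\Delta g\|=\|f-P^tf\|$. Hence
\[
\|f\|\le\|f-g\|+\|g\|\le2\max_{i\le t}\|f-P^if\|
\le2\max_{i\le t}\big(\E\|f(W_0)-f(W_i)\|_X^p\big)^{1/p}.
\]
The left side of~\eqref{eq:meso} is at most $2^p\|f\|^p$.
\end{proof}

\section{Radon partitions and dimension}\label{sec:radon}

In this section $Y$ is uniformly convex. We say that $Y$ has the \emph{$r$-Radon property}
if for all $y_1,\dots,y_r\in Y$, not necessarily distinct, the indices can be split into two
nonempty parts whose points have intersecting convex hulls. A point in both hulls is called
a \emph{Radon point}. It belongs to every convex set that contains all but one of the $y_i$.

\begin{lem}\label{lem:radon}
If $\dim Y\le D$, then $Y$ has the $(2D+3)$-Radon property.
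\end{lem}

\begin{proof}
Given $y_1,\dots,y_{2D+3}$, map the simplex of dimension $2D+2$ to $Y$ by coning along geodesics
to each $y_i$ in turn. The map is continuous by Section~\ref{sec:background}, and it sends each
face into the convex hull of the corresponding points. Its image is a compact metric space of
dimension at most $D$, so it embeds in $\R^{2D+1}$ by the Menger--N\"obeling theorem~\cite{HW}.
The topological Radon theorem~\cite{BB} says that under any continuous map from an
$(n+1)$-simplex to $\R^n$, the images of some two disjoint faces meet.
\end{proof}

The first two parts of the next lemma are due to Levi~\cite{Lev} and Jamison~\cite{Jam}. The
third is a standard fact from random sampling in optimization (compare~\cite{GW}).

\begin{lem}\label{lem:helly}
Let $Y$ have the $r$-Radon property, and let $C_1,\dots,C_n\subseteq Y$ be closed convex sets,
where $n\ge r$.
\begin{enumerate}
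\item If every $r$ of the $C_i$ have a common point, then all of them do.
\item Any $r^r$ points can be split into $r$ nonempty parts whose convex hulls have a common
point.
\item Suppose that $\bigcap_lC_l\ne\emptyset$. Fix $y_0\in Y$, and let $x_i$ be the point of
$\bigcap_{l\ne i}C_l$ nearest to $y_0$. Then $x_i\notin C_i$ for fewer than $r$ indices $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that a minimal subfamily with empty intersection has more than $r$ members. For each
of $r$ members, pick a point lying in all the other members. A Radon point of these $r$ points
lies in every member, a contradiction.

(2) We show by induction that $r^h$ points can be split into $2^h$ such parts. Given $r^{h+1}$
points, form $r$ blocks of size $r^h$. Split the $l$th block into parts $Q_{l,i}$, $i\le2^h$, whose
hulls share a point $y_l$. Let $I\sqcup J$ be a Radon partition for $y_1,\dots,y_r$. The Radon point
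lies in the hulls of all the sets $\bigcup_{l\in I}Q_{l,i}$ and $\bigcup_{l\in J}Q_{l,i}$. Finally,
take $h=r$ and merge parts.

(3) Let $R$ be the distance from $y_0$ to $\bigcap_lC_l$. If $x_i\notin C_i$, then
$d_Y(y_0,x_i)<R$, by uniqueness of nearest points. A Radon point of $r$ such $x_i$ would lie in
$\bigcap_lC_l$ at distance less than $R$ from $y_0$.
\end{proof}

Put
\[
M=r^r,\qquad \beta(\tau)=\frac{(\tau/r)^M}{2rM}\quad(0<\tau\le1).
\]
The following lemma is related to the selection theorems for abstract convexity spaces in
\cite{AKMM,HL}. Its essential feature is that the number $2M$ of samples depends on $r$ alone.

\begin{lem}[Selection]\label{lem:selection}
For all $\tau,\e\in(0,1)$ there is $\delta=\delta(r,\tau,\e)>0$ with the following property. Let $Y$
have the $r$-Radon property, and let $u$ be uniformly distributed on a finite set $U$. Let $m$ and
$\{m_u\}_{u\in U}$ be probability measures on a finite set $\Xi$ such that
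\[
\big\|\E\,m_u^{\otimes2M}-m^{\otimes2M}\big\|_1\le\delta .
\]
Let $\Xi_0\subseteq\Xi$ satisfy $m(\Xi_0)\ge\tau$, let $\phi\colon\Xi_0\to Y$, and let
$\{C_u\}_{u\in U}$ be closed convex subsets of $Y$. Call $u$ \emph{good} if
$m_u\{\zeta\in\Xi_0:\phi(\zeta)\notin C_u\}\le\beta(\tau)$. Then there is $y\in Y$ with
$\Pr[u\text{ is good and }y\notin C_u]\le\e$.
\end{lem}

\begin{proof}
Replacing $C_u$ by $Y$ when $u$ is not good, we may assume that every $u$ is good. Consider arrays
$(\zeta_{il})\in\Xi^{r\times M}$. Let $\mathcal A$ be the set of arrays for which the convex hulls of
the $r$ sets $\{\phi(\zeta_{il}):l\le M,\ \zeta_{il}\in\Xi_0\}$, $i\le r$, have a common point.

We first show that $q=m^{\otimes rM}(\mathcal A)\ge(\tau/r)^M$. In each column $l$ choose a row
$\iota(l)$ uniformly at random, independently of everything else. The entries $\zeta_{\iota(l)l}$ have
law $m^{\otimes M}$ and are independent of $\iota$. With probability at least $\tau^M$ they all lie in
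$\Xi_0$, and then their images have a partition as in Lemma~\ref{lem:helly}(2). With conditional
probability at least $r^{-M}$ the fibers of $\iota$ form this partition, in which case the array is in
$\mathcal A$.

Let $u_1,u_2,\dots$ be independent copies of $u$, and put
$Q=\big(m_{u_1}^{\otimes M}\otimes\dots\otimes m_{u_r}^{\otimes M}\big)(\mathcal A)$. The hypothesis gives
$|\E Q-q|\le r\delta$ and $|\E Q^2-q^2|\le r\delta$. Thus $\E(Q-q)^2\le3r\delta$, and
\[
\Pr[Q\le q/2]\le\delta':=12r\delta(r/\tau)^{2M}.
\]
Suppose that $Q>q/2$, so that $Q>rM\beta(\tau)$. Since all the $u_i$ are good, a union bound yields an
array in $\mathcal A$ with $\phi(\zeta_{il})\in C_{u_i}$ whenever $\zeta_{il}\in\Xi_0$. Hence
$C_{u_1}\cap\dots\cap C_{u_r}\ne\emptyset$.

Let $n=\lceil2r/\e\rceil$, and choose $\delta$ so that $n^r\delta'\le\e/2$. By
Lemma~\ref{lem:helly}(1), the sets $C_{u_1},\dots,C_{u_n}$ have a common point with probability at least
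$1-\e/2$. Fix $y_0\in Y$. Let $y$ be the point of $C_{u_1}\cap\dots\cap C_{u_{n-1}}$ nearest to $y_0$, or
$y_0$ itself if this set is empty. By Lemma~\ref{lem:helly}(3) and symmetry,
$\Pr[y\notin C_{u_n}]\le\e/2+r/n\le\e$. It remains to fix suitable values of $u_1,\dots,u_{n-1}$.
\end{proof}

\section{The random group and its simulating walks}\label{sec:model}

A \emph{labeling} $\alpha$ of $G$ assigns a word in $S^j$ to each oriented edge, with inverse words on
opposite orientations. We choose $\alpha$ uniformly at random and write $\E_\alpha$ for the expectation.
The label of a path is the concatenation of the labels of its edges. The group $\G=\G(G,d,j)$ is the
quotient of the free group on $s_1,\dots,s_d$ by the labels of all closed paths.

Let $G$ be a $(k,\sigma)$-expander. Fix a base vertex, and let $a(v)\in\G$ be the label of any path from it
to $v$. Then every path from $u$ to $v$ has label $a(u)^{-1}a(v)$ in $\G$. For each pair $u,v$ fix a
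shortest path in advance, and let $w(u,v)$ be its label, as a word. Since the edges of this path are
distinct, $w(u,v)$ is uniformly distributed in $S^{jd_G(u,v)}$.

We use the following variant of the simulation estimates of \cite{Sil,NS}.

\begin{lem}\label{lem:sim}
For $u\in V$, let $\nu_{u,\alpha}$ be a probability measure on a finite set $\Xi$ that depends only on $u$
and on the labels in the ball of radius $L$ about $u$. Put $\nu_\alpha=\frac1N\sum_u\nu_{u,\alpha}$. Then
\[
\E_\alpha\|\nu_\alpha-\E_\alpha\nu_\alpha\|_1\le|\Xi|\,(k+1)^LN^{-1/2}.
\]
\end{lem}

\begin{proof}
For each $\xi\in\Xi$, the variables $\nu_{u,\alpha}(\xi)$ and $\nu_{v,\alpha}(\xi)$ take values in $[0,1]$, and
they are independent when $d_G(u,v)>2L$. So $\nu_\alpha(\xi)$ has variance at most $(k+1)^{2L}/N$.
\end{proof}

There are at most $(2d+1)^{jL}$ words of length at most $jL$. Accordingly, we set
\[
\kappa_0=\frac1{4\log\big((2d+1)^j(k+1)\big)} .
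\]
Let $(W_i')_{i\ge0}$ be the stationary lazy walk on $G$, with matrix $A=(I+P)/2$. On scalar functions of
mean zero, $A^t$ has $\ell_2$ norm at most $e^{-\sigma t/2}$. In particular,
\begin{equation}\label{eq:mix}
|A^t(u,v)-1/N|\le e^{-\sigma t/2}\qquad(u,v\in V).
\end{equation}

\section{From simulation to fixed points}\label{sec:fixed}

\subsection{Poincar\'e inequalities at sublogarithmic scales}

Let $L=\lfloor\kappa_0\log N\rfloor$. Consider the $L+1$ random pairs of vertices
\[
(W_0,W_1),\ \dots,\ (W_0,W_L),\ (W_0',W_L').
\]
For such a pair $(U,U')$ and a fixed $\alpha$, the word $w(U,U')$ has a law $\nu_\alpha$. The mean
$\E_\alpha\nu_\alpha$ is the law of $X_{j\ell}$, where $\ell$ is distributed as $d_G(U,U')$ and is independent
of the letters. Let $\mathcal G$ be the event that $\|\nu_\alpha-\E_\alpha\nu_\alpha\|_1\le N^{-1/8}$ for all
$L+1$ pairs. By Lemma~\ref{lem:sim} and Markov's inequality,
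$\Pr[\mathcal G]\ge1-(L+1)N^{-1/8}$.

\begin{thm}\label{thm:transfer}
There are $\kappa>0$ and $N_0$, depending only on $k,\sigma,d,j,p,c$, such that the following holds when
$N\ge N_0$ and $\alpha\in\mathcal G$. Let $Y$ be $p$-uniformly convex with constant $c$, and suppose that $G$
satisfies~\eqref{eq:meso} in $Y$ with $\gamma t\le\kappa\log N$. Then every isometric action of $\G$ on $Y$ has
a fixed point.
\end{thm}

\begin{proof}
Fix $y\in Y$ and put $f(v)=a(v)y$, so that $d_Y(f(u),f(v))=d_Y(y,w(u,v)y)$. A word $w$ of length at most $jL$
satisfies $d_Y(y,wy)^p\le2d(jL)^p\En_1(y)$. For large $N$ we have $2d(jL)^pN^{-1/8}\le1$, so each of our
pairs satisfies
\begin{equation}\label{eq:transfer}
\big|\E\,d_Y(f(U),f(U'))^p-\E\,\En_{jd_G(U,U')}(y)\big|\le\En_1(y).
\end{equation}
For small $\kappa$ we have $t\le L$. By \eqref{eq:meso} and \eqref{eq:transfer},
\[
\frac1{N^2}\sum_{u,v}d_Y(f(u),f(v))^p\le2\gamma\,\Theta_{jt}(y)^p .
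\]
Both $W_0'$ and $W_L'$ are uniformly distributed. Comparing each with an independent uniform vertex, we get
$\E\,d_Y(f(W_0'),f(W_L'))^p\le2^{p+1}\gamma\,\Theta_{jt}(y)^p$.

Let $m=\lfloor\kappa_1\log N\rfloor$, where $\kappa_1=\min\{1,\sigma\kappa_0/2\}/(2\log(k+1))$.
By~\eqref{eq:mix}, for large $N$,
\[
\Pr[d_G(W_0',W_L')\le m]\le(k+1)^m\big(N^{-1}+e^{-\sigma L/2}\big)\le\tfrac12 .
\]
Recall that $\En_i\ge\Va_i\ge\Va_m$ for $i\ge m$. Applying~\eqref{eq:transfer} to the lazy pair therefore gives
\[
\tfrac12\Va_m(y)\le(2^{p+1}\gamma+1)\,\Theta_{jt}(y)^p .
\]
Hence $\Va_m(y)\le2^{p+3}\gamma\,\Theta_{jt}(y)^p$, and by~\eqref{eq:theta},
$\Theta_m(y)\le13\gamma^{1/p}\Theta_{jt}(y)$. This holds for every $y\in Y$. Put
$n=\lceil3\cdot104^p\gamma/c\rceil$. If $\kappa$ is small enough then $njt\le m$, and
Proposition~\ref{prop:criterion} applies with $jt$ in place of $t$.
\end{proof}

Theorem~\ref{thm:main}(c) is the case $t=1$. Theorem~\ref{thm:main}(a) follows from
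Corollary~\ref{cor:meso}, because $(\log N)^\theta=o(\log N)$.

\subsection{Finite-dimensional spaces}

By Lemma~\ref{lem:radon}, Theorem~\ref{thm:main}(b) is a consequence of the following.

\begin{thm}\label{thm:radon}
Fix $r\ge2$ and $\eta>0$, and let $G$ be a $(k,\sigma)$-expander of girth at least $\eta\log N$. With probability
$1-o(1)$, every isometric action of $\G$ on a uniformly convex space with the $r$-Radon property has a fixed
point.
\end{thm}

The proof considers maps $u\mapsto a(u)y$ from $V$ to $Y$ in which the point $y$ is allowed to depend on the labels
near $u$. We use Lemma~\ref{lem:selection} to shrink the image of such a map repeatedly, without enlarging the
neighborhood on which $y$ depends. As in~\cite{GST}, we exploit the fact that a bounded number of simulated
stretches of the walk suffice to cross the graph.

With $M$ and $\beta(\cdot)$ as in Section~\ref{sec:radon}, define in order
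\begin{gather*}
\kappa_2=\min\Big\{\frac{\kappa_0}{2M},\frac\eta4\Big\},\qquad
t=\lfloor\kappa_2\log N\rfloor,\qquad K=\Big\lceil\frac4{\sigma\kappa_2}\Big\rceil,\\
\beta_0=\frac{\beta(1/2)}2,\qquad \tau=\frac{\beta_0}{8K},\qquad
\e=\min\Big\{\frac{\beta(\tau)^2}8,\frac1{20d}\Big\}.
\end{gather*}
Let $\delta$ be the smaller of $\delta(r,1/2,\e/2)$ and $\delta(r,\tau,\e/2)$, and fix an integer $b$ with
$2(2M)^22^{-b}\le\delta/2$. Only $t$ depends on $N$. For large $N$, balls of radius $t+b$ in $G$ are trees, and
by~\eqref{eq:mix},
\begin{equation}\label{eq:cross}
A^{Kt}(u,v)\ge\frac1{2N}\qquad(u,v\in V).
\end{equation}

The \emph{type} $\omega(u)$ of a vertex $u$ is the isomorphism class of the rooted labeled ball of radius $b$ about
$u$. Let $\Omega$ be the finite set of possible types, and let $V_\omega$ be the set of vertices of type $\omega$. A
\emph{sample from $u$} is the pair $\zeta=(w(u,v),\omega(v))$, where $v$ has law $A^t(u,\cdot)$. Denote its law,
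for fixed $\alpha$, by $m_u$.

The same definitions apply at the root of a $k$-regular tree carrying its own independent uniform labels. In this
\emph{tree model}, let $\rho$ be the law of the type of the root, and let $m_\omega$ be the law of a sample
conditioned on that type being $\omega$. Note that $\rho$ has full support and does not depend on $N$.

\begin{lem}\label{lem:types}
With probability $1-o(1)$ the labeling $\alpha$ has the following properties.
\begin{enumerate}
\item For uniform $u\in V$ and a sample $\zeta$ from $u$, the law of $(\omega(u),\zeta)$ is within $N^{-1/8}$ in
$\|\cdot\|_1$ of the corresponding law in the tree model.
\item For every $\omega\in\Omega$, the set $V_\omega$ is nonempty and
$\big\|\,|V_\omega|^{-1}\sum_{u\in V_\omega}m_u^{\otimes2M}-m_\omega^{\otimes2M}\big\|_1\le\delta$.
\end{enumerate}
Moreover, the second marginal of each $m_\omega$ is $\rho+o(1)$.
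\end{lem}

\begin{proof}
Take $2M$ independent samples $\zeta_1,\dots,\zeta_{2M}$ from a uniform vertex $u$. Apply Lemma~\ref{lem:sim}, with
radius $t+b$, to the law of $(\omega(u),\zeta_1,\dots,\zeta_{2M})$. The mean of this law is its counterpart in the tree
model, and the bound in the lemma is
\[
|\Omega|^{2M+1}(2d+1)^{2Mjt}(k+1)^{t+b}N^{-1/2}=O(N^{-1/4}).
\]
So with probability $1-o(1)$ the two laws are within $N^{-1/8}$. This gives (1). It also shows that the two laws
remain within $o(1)$ after conditioning on any $\omega$.

Now work in the tree. With probability $1-o(1)$, the endpoint of the lazy walk has depth greater than $2b$. Its type is
then independent of the type of the root, which proves the last assertion. Its ancestor at depth $b$ is uniform among
at least $2^b$ vertices. So with probability at least $1-(2M)^22^{-b}-o(1)$, all $2M$ endpoints have depth greater than
$2b$ and have distinct ancestors at depth $b$. In that case the samples depend on disjoint sets of edges outside the
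ball of radius $b$ about the root. Fix the labels in this ball, and give each sample its own independent labels outside
it. This produces the law $m_\omega^{\otimes2M}$, and it changes the joint law of the samples by at most $\delta/2+o(1)$.
This proves (2).
\end{proof}

Fix a labeling as in Lemma~\ref{lem:types}, and let $\G$ act isometrically on a space $Y$ that satisfies~\eqref{eq:conv}
and has the $r$-Radon property. From now on $N$ is large in terms of $k,\sigma,d,j,\eta,r$ only.

A \emph{rule} is a map $y\colon\Omega\to Y$. It defines
\[
f_y(u)=a(u)\,y(\omega(u)),\qquad \phi_y(w,\omega')=w\,y(\omega').
\]
If $\zeta$ is the sample from $u$ with endpoint $v$, then $a(u)\phi_y(\zeta)=f_y(v)$. Call a triple $(y,z,R)$
\emph{admissible} if $f_y(u)\in B(z,R)$ for all but at most $\e N$ vertices $u$. We first show that control on some of the
types can be spread to all of them.

\begin{lem}\label{lem:spread}
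Let $\tau'\in\{1/2,\tau\}$, and let $\Omega_0\subseteq\Omega$ satisfy $\rho(\Omega_0)\ge2\tau'$. Suppose that a rule $y$, a
point $z$ and a radius $R$ are such that
\[
F=\{v\in V:\ \omega(v)\in\Omega_0,\ f_y(v)\notin B(z,R)\}
\]
has at most $\beta(\tau')N/2$ elements. Then $(y',z,R)$ is admissible for some rule $y'$.
\end{lem}

\begin{proof}
For each $\omega\in\Omega$, apply Lemma~\ref{lem:selection} with parameters $\tau'$ and $\e/2$ to
\[
U=V_\omega,\quad m=m_\omega,\quad \Xi_0=\{(w,\omega'):\omega'\in\Omega_0\},\quad
\phi=\phi_y,\quad C_u=B(a(u)^{-1}z,R).
\]
Its hypotheses hold by Lemma~\ref{lem:types}, since $m_\omega(\Xi_0)\ge2\tau'-o(1)$. Let $y'(\omega)$ be the point
obtained. Then $f_{y'}(u)\in B(z,R)$ for all good $u$, with at most $\e N/2$ exceptions in total.

A vertex $u$ is good exactly when $A^t\mathbf 1_F(u)\le\beta(\tau')$. The function $A^t\mathbf 1_F$ has mean at most
$\beta(\tau')/2$ and variance at most $e^{-\sigma t}$. By Chebyshev's inequality, only $o(N)$ vertices are not good.
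\end{proof}

\begin{lem}\label{lem:shrink}
Let $\lambda=\big(1-\frac c4(2K)^{-p}\big)^{1/p}\in[\frac12,1)$. If $(y,z,R)$ is admissible and $R>0$, then there is an
admissible triple $(y',z',\lambda R)$ with $d_Y(z,z')\le2R$.
\end{lem}

\begin{proof}
Suppose first that some ball $B(z',R/2)$ contains $f_y(u)$ for all but at most $\beta_0N$ vertices $u$. This ball meets
$B(z,R)$, and Lemma~\ref{lem:spread} applies to it with $\Omega_0=\Omega$ and $\tau'=1/2$.

Otherwise, for every $u$ there are more than $\beta_0N$ vertices $v$ with $d_Y(f_y(u),f_y(v))>R/2$.
By~\eqref{eq:cross},
\[
\Pr\big[d_Y(f_y(W_0'),f_y(W_{Kt}'))>R/2\big]\ge\beta_0/2 .
\]
Cutting the walk into $K$ stretches and using stationarity, we get
\[
\Pr\Big[d_Y(f_y(W_0'),f_y(W_t'))>\frac R{2K}\Big]\ge\frac{\beta_0}{2K}=4\tau .
\]
Put $\Xi_\omega=\{\zeta:d_Y(y(\omega),\phi_y(\zeta))>R/(2K)\}$. By Lemma~\ref{lem:types}(1),
$\sum_\omega\rho(\omega)m_\omega(\Xi_\omega)\ge3\tau$. Hence the set
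$\Omega_0=\{\omega:m_\omega(\Xi_\omega)\ge\tau\}$ satisfies $\rho(\Omega_0)\ge2\tau$.

For each $\omega\in\Omega_0$, apply Lemma~\ref{lem:selection} with parameters $\tau$ and $\e/2$ to
\[
U=V_\omega,\quad m=m_\omega,\quad \Xi_0=\Xi_\omega,\quad
\phi(\zeta)=[y(\omega),\phi_y(\zeta)]_{1/2},\quad C_u=B(a(u)^{-1}z,\lambda R).
\]
Let $y''(\omega)$ be the point obtained, and define $y''$ arbitrarily outside $\Omega_0$.

Let $u\in V_\omega$, and let $\zeta\in\Xi_\omega$ be the sample from $u$ with endpoint $v$. If both $f_y(u)$ and $f_y(v)$
lie in $B(z,R)$, then $\phi(\zeta)\in C_u$ by~\eqref{eq:mid}. For $(u,v)=(W_0',W_t')$, the probability that one of these two
points lies outside $B(z,R)$ is at most $2\e$. By Markov's inequality, at most $2\e N/\beta(\tau)\le\beta(\tau)N/4$ vertices
with type in $\Omega_0$ are not good. So the number of $u$ with $\omega(u)\in\Omega_0$ and
$f_{y''}(u)\notin B(z,\lambda R)$ is at most
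\[
\beta(\tau)N/4+\e N/2\le\beta(\tau)N/2 .
\]
Lemma~\ref{lem:spread} with $\tau'=\tau$ now gives the result, with $z'=z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radon}]
Any rule and any center form an admissible triple with a large enough radius. Iterating Lemma~\ref{lem:shrink}, we obtain
admissible triples $(y_i,z_i,R_i)$ in which $R_i\to0$ geometrically and $z_i$ converges to a point $z$. Since $V$ is finite,
along a subsequence the set $V'=\{u:f_{y_i}(u)\in B(z_i,R_i)\}$ does not depend on $i$. For $u\in V'$ we have
$y_i(\omega(u))\to a(u)^{-1}z$ along this subsequence. So there is a rule $y$ with $f_y=z$ on $V'$.

As $|V'|\ge(1-\e)N$, a uniform vertex $u$ and a sample $(w,\omega')$ from it satisfy $y(\omega(u))=w\,y(\omega')$ with
probability at least $1-2\e$. By Lemma~\ref{lem:types}(1), in the tree model there is probability at least $1-3\e$ that the
same identity holds and the endpoint has depth greater than $2b$.

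Condition on a suitable such endpoint, and on suitable labels in the balls of radius $b$ about the root and the endpoint. This
fixes both types, as well as a prefix and a suffix of $w$. The nonempty middle part of $w$ remains uniformly random. We obtain
points $x_1,x_2\in Y$ and an integer $\ell\ge1$ with $\Pr[X_\ell x_2=x_1]\ge1-3\e$. Conditioning on the first letter gives
\[
\Pr[X_{\ell-1}x_2=s^{-1}x_1]\ge1-6d\e>\tfrac12\qquad\text{for every }s\in S .
\]
Thus all the points $s^{-1}x_1$ are equal to a single point $x_3$. Since $S$ is symmetric, every $s\in S$ interchanges $x_1$ and
$x_3$. Their midpoint is fixed by $\G$.
\end{proof}

\subsection{The infinite union}

\begin{proof}[Proof of Theorem~\ref{thm:monster}]
The event $\mathcal G$ does not depend on $p$ or $c$, and the event in Theorem~\ref{thm:radon} depends on $Y$ only through $r$. For
the graphs $G_n$ their probabilities tend to $1$. So almost surely $\mathcal G$ occurs for infinitely many $n$ and, in the high girth
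case, so does the event of Theorem~\ref{thm:radon} for each $r$. The group $\G(G,d,j)$ is a quotient of every $\G(G_n,d,j)$. This
proves the theorem for isometric actions on finite-dimensional spaces and on Banach spaces satisfying~\eqref{eq:conv}.

Now let $X$ be superreflexive. By Pisier's renorming theorem~\cite{Pi1}, it has an equivalent norm satisfying
\[
\Big\|\frac{x+y}2\Big\|^p+c_0\|x-y\|^p\le\frac{\|x\|^p+\|y\|^p}2
\]
for some $p\ge2$ and $c_0>0$. Let $\pi$ be the linear part of a uniformly Lipschitz affine action, and put
$\Lambda=\sup_g\|\pi(g)\|$. As in~\cite{BFGM}, the action is isometric for the equivalent norm $\|x\|'=\sup_g\|\pi(g)x\|$. Since
$\|\pi(g)x\|\ge\|x\|'/\Lambda$ for every $g$, the new norm satisfies the same inequality with $c_0/\Lambda^p$ in place of $c_0$. It is
therefore strictly convex, so its geodesics are line segments. For $t\le\frac12$ write
$(1-t)x+ty=(1-2t)x+2t\cdot\frac{x+y}2$, and argue symmetrically for $t\ge\frac12$. Convexity then gives~\eqref{eq:conv} with
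$c=2c_0/\Lambda^p$, and the isometric case applies.
\end{proof}

\end{document}
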